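# Sharp semiclassical inequalities below Riesz exponent one, and near-Pólya bounds, on arbitrary domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Berezin–Li–Yau and Kröger inequalities hold, with their sharp constants, for a range of Riesz exponents below 1 on every bounded open set in every dimension. We also prove Pólya's Dirichlet inequality on all such sets up to a factor 1.103 in the plane and 1.316 in any dimension, together with a Neumann counterpart. The method is to sweep the domain by hyperplanes and follow the phase of the Cayley transform of an M-function.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded open set. No regularity or topological assumption is made. The *index* of a quadratic form is the supremum of the dimensions of the subspaces on which it is negative definite.

Let $N^D(\lambda)$ and $N^N(\lambda)$ be the indices of $\int_\Omega(|\nabla u|^2-\lambda|u|^2)$ on $H^1_0(\Omega)$ and $H^1(\Omega)$. They count the Dirichlet and Neumann eigenvalues below $\lambda$, and $N^N$ may be infinite. For $\gamma>0$ put

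$$R^{D/N}_\gamma(\lambda)=\gamma\int_0^\lambda(\lambda-\mu)^{\gamma-1}N^{D/N}(\mu)\,d\mu=\operatorname{tr}(-\Delta^{D/N}-\lambda)_-^\gamma ,$$

and let $R_0=N$. The semiclassical counterpart is

$$W_\gamma(\lambda)=\frac{|\Omega|}{(2\pi)^d}\int_{|\xi|^2<\lambda}(\lambda-|\xi|^2)^\gamma\,d\xi .$$

The problem is to decide for which $\gamma$ one has

$$R^D_\gamma(\lambda)\le W_\gamma(\lambda)\le R^N_\gamma(\lambda)\qquad\text{for all }\lambda>0.\tag{1}$$

The case $\gamma=0$ is Pólya's conjecture.

### Previous results

**Sharp inequalities.** For arbitrary domains, (1) holds for $\gamma\ge1$, by Berezin [2], Li–Yau [10] and Kröger [7]; see also Laptev [8]. Frank and Larson [5] extended it to some $\gamma<1$ for *convex* domains.

Pólya's conjecture is known for special classes, including tiling domains (Pólya, Kellner) and discs [4]. Tang and Wang [15, 16] recently proved it for simply connected planar domains, assumed Lipschitz in the Neumann case. To my knowledge, neither half of (1) was known on arbitrary domains for any $\gamma<1$.

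**Pólya's inequalities up to a constant.** The classical bounds are

$$N^D\le(1+2/d)^{d/2}\,W_0,\qquad N^N\ge\tfrac{2}{d+2}\,W_0 .$$

The Dirichlet constant was recently improved in [14, 17, 18]. The best planar value known to me is Speciel's $N^D\le\frac32W_0$ [14]. For convex planar domains, Filonov [3] had obtained $N^N\ge0.627\,W_0$.

**Remainders.** One has $N-W_0=O(\lambda^{(d-1)/2})$ on smooth domains [13]. On Lipschitz domains the standard estimate has an additional factor $\log\lambda$; see [11].

### New results

**Theorem 1.** For every $d\ge2$ there is $\gamma_d<1$ such that both inequalities in (1) hold for all $\gamma\ge\gamma_d$ and all bounded open sets $\Omega\subset\mathbb R^d$.

**Theorem 2.** For all bounded open $\Omega\subset\mathbb R^d$ and all $\lambda>0$,

$$N^D(\lambda)\le\alpha_dW_0(\lambda),\qquad N^N(\lambda)\ge\beta_dW_0(\lambda),$$

where

$$\beta_d=\frac{2\,\Gamma(\frac d2+1)}{\sqrt\pi\,\Gamma(\frac{d+3}2)}\ge\sqrt{\frac8{\pi(d+2)}},\qquad \alpha_d=\frac{\sqrt d}2\Big(1+\frac1d\Big)^{\frac{d+1}2}\beta_d<\sqrt{\frac{2e}\pi}.$$

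| | Li–Yau | $\alpha_d$ | Kröger | $\beta_d$ |
|---|---|---|---|---|
| $d=2$ | $2$ | $2\sqrt3/\pi\approx1.103$ | $1/2$ | $8/(3\pi)\approx0.849$ |
| $d=3$ | $2.152$ | $2/\sqrt3\approx1.155$ | $2/5$ | $3/4$ |
| $d\to\infty$ | $e$ | $\sqrt{2e/\pi}<1.316$ | $\sim2/d$ | $\sim\sqrt{8/(\pi d)}$ |

In the plane, with Neumann eigenvalues numbered from $\mu_0=0$, this gives

$$\lambda_k\ge0.906\cdot\frac{4\pi k}{|\Omega|},\qquad \mu_k\le1.179\cdot\frac{4\pi k}{|\Omega|}.$$

The corresponding factors in [14] and [7] are $2/3$ and $2$.

To state the third result, define

$$\omega(r)=\sup_{|h|\le r}|\Omega\,\triangle\,(\Omega+h)|,\qquad \mathcal S(\lambda)=\lambda^{d/2}\omega(\lambda^{-1/2}).$$

If $\Omega$ has finite perimeter, then $\mathcal S(\lambda)\le\operatorname{Per}(\Omega)\,\lambda^{(d-1)/2}$.

**Theorem 3.** There is $C_d$ such that for all bounded open $\Omega\subset\mathbb R^d$ and all $\lambda>0$,

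$$N^D(\lambda)\le W_0(\lambda)+C_d\,\mathcal S(\lambda),\qquad N^N(\lambda)\ge W_0(\lambda)-C_d\,\mathcal S(\lambda).$$

The Dirichlet statements extend to open sets of finite measure by exhaustion. Pólya's conjecture itself is not proved here. The exponent $\gamma_d$ is effective, but I have not computed or optimized it.

### Method and credit

The starting point is the M-function approach of Ryzhov [12], which has three ingredients:

- eigenvalues are detected by kernels of a boundary operator $M(z)$ [12, Theorem 5.2];
- $M(z)$ is monotone in $z$ [12, Theorem 3.3];
- $M(z)$ can be replaced by its Cayley transform [12, §6].

We apply these with a moving hyperplane as the boundary. The irregular set $\partial\Omega$ then enters only through the coefficients of an ordinary differential system.

For such systems the Cayley transform is the matrix Prüfer transformation of Atkinson [1]. The idea of obtaining the Weyl term from the total phase of a unitary operator is due to Tang and Wang [15], who transport along a closed planar boundary curve. Reduction to matrix-valued problems in one variable is in the spirit of Laptev–Weidl [9]. Passing below $\gamma=1$ by spending a gain at $\gamma=1$ follows Frank–Larson [5].

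**Conventions.** Constants $c,C>0$ depend only on $d$. For operators, $\|\cdot\|_1$ and $\|\cdot\|_2$ are the trace and Hilbert–Schmidt norms. All statements are scale invariant, so we prove them at $\lambda=1$. We write $\mathcal S=\omega(1)$ and

$$q[u]=\int_\Omega(|\nabla u|^2-|u|^2).$$

The triangle inequality gives $\omega(nr)\le n\,\omega(r)$ for $n\in\mathbb N$. Hence

$$\omega(r)\le2r\,\mathcal S\qquad(r\ge1).\tag{2}$$

## 2. The phase of the M-function

**Lemma 4.** Let $G,V$ be bounded measurable Hermitian $n\times n$ matrix functions on $(a,b)$, with $G\ge\varepsilon>0$ and $V\le G$. Put

$$\mathfrak h_{G,V}[w]=\int_a^b\big(\langle G^{-1}w',w'\rangle-\langle Vw,w\rangle\big)\,dt .$$

(i) The index of $\mathfrak h_{G,V}$ on $H_0^1$ is at most $\frac1\pi\int_a^b\operatorname{tr}G\,dt$.

(ii) The index of $\mathfrak h_{G,V}$ on $H^1$ is at least $\frac1\pi\int_a^b\operatorname{tr}V\,dt$.

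*Proof.* The index is the number of negative eigenvalues $z$ of $-(G^{-1}w')'-Vw=zw$, with Dirichlet or Neumann conditions respectively. For real $z$, solve the matrix system

$$Y'=GZ,\qquad Z'=-(V+z)Y,$$

with $(Y,Z)(a)=(0,I)$ in case (i) and $(Y,Z)(a)=(I,0)$ in case (ii). Since

$$(Y^*Z)'=Z^*GZ-Y^*(V+z)Y,\tag{3}$$

the matrix $Y^*Z$ is Hermitian. Therefore $(Z\pm iY)^*(Z\pm iY)=Y^*Y+Z^*Z>0$, and

$$U=(Z+iY)F,\qquad F=(Z-iY)^{-1},$$

defines a unitary matrix $U$. Where $Y$ is invertible, $U$ is the Cayley transform of $ZY^{-1}$, the M-function of the interval $(a,t)$. We have

$$ZF=\tfrac12(U+I),\qquad YF=\tfrac1{2i}(U-I).\tag{4}$$

Thus the multiplicity of $z$ as an eigenvalue is $\dim\ker(U(b,z)-I)$ in case (i), and $\dim\ker(U(b,z)+I)$ in case (ii).

If a dot denotes differentiation in either $t$ or $z$, direct calculation gives

$$-iU^*\dot U=2F^*(Z^*\dot Y-Y^*\dot Z)F.\tag{5}$$

*Dependence on $t$.* Let $\Phi_0=0$ in case (i) and $\Phi_0=n\pi$ in case (ii). Define

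$$\Phi(z)=\Phi_0+\int_a^b\operatorname{tr}(-iU^*\partial_tU)\,dt .$$

This is a continuous argument of $\det U(b,z)$. By (4) and (5), at $z=0$ the integrand equals $2\operatorname{tr}(GJ+V(I-J))$, where $J=(2+U+U^*)/4$. Since $0\le J\le I$ and $V\le G$,

$$2\int_a^b\operatorname{tr}V\,dt\le\Phi(0)-\Phi_0\le2\int_a^b\operatorname{tr}G\,dt.\tag{6}$$

Choose $z_0<0$ with $V+z_0\le-I$. There are no eigenvalues at or below $z_0$. At $z=z_0$, (3) gives $Y^*Z>0$ for $t>a$, so $\operatorname{Im}U=2F^*Y^*ZF>0$. The eigenvalues of $U(t,z_0)$ therefore have arguments in $(0,\pi)$. The sum of these arguments is continuous in $t$ and tends to $\Phi_0$ as $t\downarrow a$. At $t=b$ it consequently equals $\Phi(z_0)$.

*Dependence on $z$.* The differential system gives

$$(Z^*\partial_zY-Y^*\partial_zZ)'=Y^*Y.$$

Moreover $\int_a^bY^*Y\,dt>0$, because $Yv\equiv0$ forces $Zv\equiv0$ and hence $v=0$. By (5), $-iU^*\partial_zU>0$ at $t=b$.

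By analytic perturbation theory, the eigenvalues of $U(b,z)$ are $e^{i\varphi_j(z)}$, with $\varphi_j$ continuous and strictly increasing, and $\varphi_j(z_0)\in(0,\pi)$. By continuity, $\sum_j\varphi_j(z)=\Phi(z)$.

In case (i) the index is

$$\sum_j\#\{k\ge1:2\pi k<\varphi_j(0)\}\le\frac{\Phi(0)}{2\pi}.$$

In case (ii) it is

$$\sum_j\#\{k\ge0:\pi+2\pi k<\varphi_j(0)\}\ge\frac{\Phi(0)-n\pi}{2\pi}.$$

Now apply (6). ∎

No derivative of $G$ or $V$ appears in these bounds. This is why the cross-sections of $\Omega$ may vary arbitrarily below.

## 3. Slicing, and proof of Theorem 2

Put $m=d-1$ and write points as $(t,x)\in\mathbb R\times\mathbb R^m$. Assume $\Omega\subset(a,b)\times Q$, where $Q=(0,\ell)^m$.

For $\theta\in[0,2\pi/\ell)^m$, use the orthonormal basis

$$\ell^{-m/2}e^{i\xi\cdot x},\qquad\xi\in\theta+\tfrac{2\pi}\ell\mathbb Z^m,$$

of $L^2(Q)$. Functions of $\xi$ act as diagonal operators. In Sections 3 and 4, unlabelled norms and inner products are those of $L^2(Q)$.

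If $\mathbb E$ denotes the average over $\theta$, then

$$\mathbb E\,\ell^{-m}\sum_\xi f(\xi)=(2\pi)^{-m}\int_{\mathbb R^m}f\qquad(f\ge0).\tag{7}$$

We discard the null set of $\theta$ for which some $|\xi|=1$. Let $P$ be the finite-rank projection onto the modes $|\xi|<1$, and let $P^\perp=I-P$.

Let $\chi=\chi_t$ be the indicator of $\{x:(t,x)\in\Omega\}$, extended periodically. Multiplication by a periodic function $\rho$ has matrix $\hat\rho(\xi-\eta)$, where $\hat\rho(\kappa)=\ell^{-m}\int_Q\rho\, e^{-i\kappa\cdot x}dx$. In particular, for a bounded, compactly supported symbol $B\ge0$,

$$\mathbb E\int_a^b\operatorname{tr}(B^{1/2}\chi_tB^{1/2})\,dt=\frac{|\Omega|}{(2\pi)^m}\int B.\tag{8}$$

Evaluating a beta integral gives

$$\frac{|\Omega|}{\pi(2\pi)^m}\int_{\mathbb R^m}(1-|\xi|^2)_+\,d\xi=\beta_dW_0(1).\tag{9}$$

### The Dirichlet bound

Fix $s>0$ and take

$$B(\xi)=\frac{(1+s^2-|\xi|^2)_+}{2s}.$$

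On the finite-dimensional space $\operatorname{ran}B$, put $G(t)=B^{1/2}\chi_tB^{1/2}+\varepsilon$. For $u\in C_c^\infty(\Omega)$, put $w(t)=B^{1/2}u(t,\cdot)$.

Since $u_t=\chi u_t$, every $p\in\operatorname{ran}B$ satisfies

$$2\operatorname{Re}\langle w',p\rangle=2\operatorname{Re}\langle u_t,\chi B^{1/2}p\rangle\le\|u_t\|^2+\langle Gp,p\rangle .$$

Taking $p=G^{-1}w'$ gives $\langle G^{-1}w',w'\rangle\le\|u_t\|^2$.

Since $u=\chi u$, expanding $\|\chi Bu-su\|^2\ge0$ gives

$$\langle Gw,w\rangle\ge\|\chi Bu\|^2\ge2s\langle Bu,u\rangle-s^2\|u\|^2\ge\|u\|^2-\|\nabla_xu\|^2 .$$

Hence $\mathfrak h_{G,G}[w]\le q[u]$. The map $u\mapsto w$ thus sends a negative subspace for $q$ injectively to a negative subspace for $\mathfrak h_{G,G}$. By density of $C_c^\infty(\Omega)$ and Lemma 4(i),

$$N^D(1)\le\frac1\pi\int_a^b\operatorname{tr}G\,dt .$$

Let $\varepsilon\to0$, average over $\theta$, and use (8) and (9):

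$$N^D(1)\le\frac{(1+s^2)^{(d+1)/2}}{2s}\,\beta_dW_0(1).$$

The choice $s=d^{-1/2}$ gives $\alpha_d$.

### The Neumann bound

Define $V(t)$ on $\operatorname{ran}P$ by

$$\langle V(t)f,f\rangle=\int_Q\chi_t\,(|f|^2-|\nabla_xf|^2)\,dx .$$

Then $V\le I$, and $\int_a^b\operatorname{tr}V\,dt=|\Omega|\,\ell^{-m}\sum_\xi(1-|\xi|^2)_+$.

Any $w\in H^1((a,b);\operatorname{ran}P)$ restricts to a function $u\in H^1(\Omega)$. Enlarging the domain of integration of $|u_t|^2$ gives $q[u]\le\mathfrak h_{I,V}[w]$. Restriction is therefore injective on negative subspaces for $\mathfrak h_{I,V}$. Lemma 4(ii), (7) and (9) give $N^N(1)\ge\beta_dW_0(1)$.

Finally, log-convexity of $\Gamma$ gives

$$\frac8{\pi(d+2)}\le\beta_d^2\le\frac8{\pi(d+1)}.$$

Hence $\alpha_d^2\le\frac2\pi(1+1/d)^d<2e/\pi$. ∎

## 4. Proof of Theorem 3

From now on,

$$B(\xi)=(1-|\xi|^2)_+^{1/2},\qquad A(\xi)=(|\xi|^2-1)_+^{1/2}.$$

Since $2\int B$ is the volume of the unit ball of $\mathbb R^d$, formula (8) yields exactly the Weyl term:

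$$\frac1\pi\,\mathbb E\int_a^b\operatorname{tr}(B^{1/2}\chi_tB^{1/2})\,dt=W_0(1).\tag{10}$$

### 4.1. The Dirichlet bound

**Step 1: comparison of forms.** Define operators from $\operatorname{ran}P$ to $L^2(Q)$ by

$$S=P^\perp\chi B^{1/2},\qquad T=[B,\chi]B^{-1/2}.$$

On $\operatorname{ran}P$, put

$$G=B^{1/2}\chi B^{1/2}+S^*S+2T^*T+\varepsilon .$$

For $u\in C_c^\infty(\Omega)$, let $w=B^{1/2}u$ and $y=P^\perp u$. Since $u=\chi u$ and $By=0$,

$$(1-\chi)Bu=[B,\chi]u=Tw+B\chi y .$$

Using $\|Bu\|^2=\|\chi Bu\|^2+\|(1-\chi)Bu\|^2$, we obtain

$$\|u\|^2-\|\nabla_xu\|^2=\|Bu\|^2-\|Ay\|^2\le\langle Gw,w\rangle+2\|B\chi y\|^2-\|Ay\|^2.\tag{11}$$

For $p\in\operatorname{ran}P$, put $f=\chi B^{1/2}p$. Then

$$\begin{aligned}2\operatorname{Re}\langle w',p\rangle=2\operatorname{Re}\langle u_t,f\rangle&\le\|Pu_t\|^2+\|Pf\|^2+\tfrac12\|P^\perp u_t\|^2+2\|P^\perp f\|^2\\&\le\|u_t\|^2-\tfrac12\|y'\|^2+\langle Gp,p\rangle .\end{aligned}$$

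Thus $\langle G^{-1}w',w'\rangle\le\|u_t\|^2-\frac12\|y'\|^2$. Together with (11), this gives

$$q[u]\ge\mathfrak h_{G,G}[w]+\mathfrak r[y],\qquad \mathfrak r[y]=\int_{\mathbb R}\big(\tfrac12\|y'\|^2+\|Ay\|^2-2\|B\chi y\|^2\big)\,dt .$$

The index of a sum is at most the sum of the indices. By Lemma 4(i),

$$N^D(1)\le\frac1\pi\int_a^b\operatorname{tr}G\,dt+\operatorname{ind}\mathfrak r.\tag{12}$$

**Step 2: the high frequencies.** On $L^2(\mathbb R;\operatorname{ran}P^\perp)$, let $L=-\frac12\partial_t^2+A^2$ and $K=B\chi L^{-1/2}$. With $g=L^{1/2}y$ we have $\mathfrak r[y]=\|g\|^2-2\|Kg\|^2$, the norms now including the variable $t$. Hence $\operatorname{ind}\mathfrak r\le2\|K\|_2^2$.

Since $\frac1{2\pi}\int(\tau^2/2+A^2)^{-1}d\tau=1/(\sqrt2A)$, this reads

$$\operatorname{ind}\mathfrak r\le\sqrt2\int_a^b\sum_{|\xi|<1<|\eta|}\frac{B(\xi)^2}{A(\eta)}\,|\hat\chi_t(\xi-\eta)|^2\,dt .$$

Put $\delta(\eta)=\big|1-|\eta|^2\big|$ and

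$$k(\xi,\eta)=\frac{(B(\xi)-B(\eta))^2}{\delta(\eta)^{1/2}}+B(\xi)\,\mathbf 1_{|\eta|>1}.$$

The first term accounts for $\|T\|_2^2$ when $|\eta|<1$, and for $\operatorname{ind}\mathfrak r$ when $|\eta|>1$. The second accounts for $\|S\|_2^2$. Let $\varepsilon\to0$ in (12) and average, using (7) and (10):

$$N^D(1)\le W_0(1)+C\sum_{\kappa\in\frac{2\pi}\ell\mathbb Z^m}\sigma(\kappa)\int k(\eta+\kappa,\eta)\,d\eta,\tag{13}$$

where $\sigma(\kappa)=\ell^m\int_a^b|\hat\chi_t(\kappa)|^2dt$.

**Step 3: the kernel.** We claim that

$$\int k(\eta+\kappa,\eta)\,d\eta\le C\min(1,|\kappa|^{3/2}).\tag{14}$$

The integrand is at most $\delta^{-1/2}+1$ and is supported in two unit balls. The integral is therefore uniformly bounded.

Now let $|\kappa|\le1/10$. On the support we have $|\eta|\le2$, so $\big||\eta+\kappa|^2-|\eta|^2\big|\le5|\kappa|$. The set $\{|\eta|\le2,\ \delta\le r\}$ has measure at most $Cr$. There are three regions.

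- Where $\delta\le10|\kappa|$, both $B(\eta)$ and $B(\eta+\kappa)$ are at most $C|\kappa|^{1/2}$. Hence $k\le C|\kappa|\delta^{-1/2}+C|\kappa|^{1/2}$, which contributes at most $C|\kappa|^{3/2}$.
- Where $\delta>10|\kappa|$ and $|\eta|>1$, the integrand vanishes.
- Where $\delta>10|\kappa|$ and $|\eta|<1$, we have $|B(\eta+\kappa)-B(\eta)|\le5|\kappa|\delta^{-1/2}$. Hence $k\le25|\kappa|^2\delta^{-3/2}$, which again contributes at most $C|\kappa|^{3/2}$.

This proves (14).

**Step 4: summation.** By Parseval's identity, and because $\chi$ takes only the values 0 and 1,

$$\sum_\kappa|e^{i\kappa\cdot h}-1|^2\sigma(\kappa)=\int_a^b\!\!\int_Q|\chi_t(x+h)-\chi_t(x)|\,dx\,dt\le\omega(|h|).\tag{15}$$

Average over $|h|\le2^j$ and use (2). This gives

$$\sum_{|\kappa|\ge2^{-j}}\sigma(\kappa)\le C\,2^j\mathcal S\qquad(j\ge0).$$

By (14), the sum in (13) is at most $C\mathcal S\sum_{j\ge0}2^{-3j/2}2^j\le C\mathcal S$. ∎

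### 4.2. The Neumann bound

For $w\in H^1((a,b);\operatorname{ran}P)$, let $u$ be the restriction of $B^{-1/2}w$ to $\Omega$. Write $B_\xi=B(\xi)$. As in Section 3,

$$q[u]\le\int_a^b\Big(\langle B^{-1}w',w'\rangle-\big\langle(B^{1/2}\chi_tB^{1/2}+E[\chi_t])w,w\big\rangle\Big)\,dt,$$

where, for real periodic $\rho$, the Hermitian matrix $E[\rho]$ has entries

$$E[\rho](\xi,\eta)=\hat\rho(\xi-\eta)\,\frac{1-\xi\cdot\eta-B_\xi B_\eta}{\sqrt{B_\xi B_\eta}},\qquad|\xi|,|\eta|<1 .$$

Take $G=B$ and $V=B^{1/2}\chi_tB^{1/2}-|E[\chi_t]|$. Then $V\le G$ and $q[u]\le\mathfrak h_{G,V}[w]$. Lemma 4(ii) and (10) give

$$N^N(1)\ge W_0(1)-\frac1\pi\int_a^b\mathbb E\,\|E[\chi_t]\|_1\,dt.\tag{16}$$

A matrix $\hat\rho(\xi-\eta)f(\xi)g(\eta)$ is the integral, against $\ell^{-m}\rho(x)\,dx$, of the rank-one matrices $f(\xi)e^{-i\xi\cdot x}\,g(\eta)e^{i\eta\cdot x}$. By Cauchy–Schwarz and (7), its averaged trace norm is at most

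$$(2\pi)^{-m}\|\rho\|_{L^1(Q)}\|f\|_{L^2}\|g\|_{L^2},\tag{17}$$

where the $L^2$ norms are taken over the unit ball. In that ball, $\{B<r\}$ has measure at most $Cr^2$. In particular $B^{-1/2}\in L^2$, and (17) gives

$$\mathbb E\,\|E[\rho]\|_1\le C\|\rho\|_{L^1(Q)}.\tag{18}$$

Next, $|\xi|^2+B_\xi^2=1$ implies

$$1-\xi\cdot\eta-B_\xi B_\eta=(\xi-\eta)\cdot\frac{\xi B_\eta-\eta B_\xi}{B_\xi+B_\eta}.$$

For smooth periodic $\rho$ we therefore have

$$E[\rho](\xi,\eta)=-i\,\widehat{\nabla\rho}(\xi-\eta)\cdot\int_0^\infty\big(\xi B_\xi^{-1/2}B_\eta^{1/2}-\eta B_\xi^{1/2}B_\eta^{-1/2}\big)e^{-sB_\xi}e^{-sB_\eta}\,ds .$$

The same measure estimate gives

$$\|B^{-1/2}e^{-sB}\|_{L^2}\le C(1+s)^{-1/2},\qquad\|B^{1/2}e^{-sB}\|_{L^2}\le C(1+s)^{-3/2}.$$

The product of these bounds is integrable in $s$, so (17) yields

$$\mathbb E\,\|E[\rho]\|_1\le C\|\nabla\rho\|_{L^1(Q)}.\tag{19}$$

Fix a smooth $\phi\ge0$ supported in the unit ball of $\mathbb R^m$, with $\int\phi=1$. Apply (18) to $\chi_t-\phi*\chi_t$ and (19) to $\phi*\chi_t$. The inequality in (15), together with $\int\nabla\phi=0$, gives

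$$\int_a^b\big(\|\chi_t-\phi*\chi_t\|_{L^1(Q)}+\|\nabla\phi*\chi_t\|_{L^1(Q)}\big)\,dt\le C\mathcal S .$$

Since $E[\rho]$ is linear in $\rho$, (16) gives $N^N(1)\ge W_0(1)-C\mathcal S$. ∎

## 5. A matching gain at exponent one

The quantity $\mathcal S$ bounds the possible loss at $\gamma=0$. We now show that it also bounds the gain at $\gamma=1$ from below. The exact formulas for the gain come from the classical proofs; compare [6, 8].

**Proposition 5.** There is $c_d>0$ such that for all bounded open $\Omega$ and all $\lambda>0$,

$$R_1^D(\lambda)\le W_1(\lambda)-c_d\lambda\,\mathcal S(\lambda),\qquad R_1^N(\lambda)\ge W_1(\lambda)+c_d\lambda\,\mathcal S(\lambda).$$

*Proof.* Take $\lambda=1$. In this section $\chi=\mathbf 1_\Omega$, and $\hat\chi$ is its unitary Fourier transform on $\mathbb R^d$. Put

$$\mathcal T=\int_{|\kappa|>3}|\hat\chi(\kappa)|^2\,d\kappa .$$

**Step 1: $\mathcal S\le48\,\mathcal T$.** Let

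$$v(h)=|\Omega\,\triangle\,(\Omega+h)|=\int4\sin^2(\kappa\cdot h/2)\,|\hat\chi|^2\,d\kappa .$$

Since $v(2h)\le2v(h)$,

$$2v(h)\le4v(h)-v(2h)=\int16\sin^4(\kappa\cdot h/2)\,|\hat\chi|^2\,d\kappa .$$

If $|h|\le1/3$ and $|\kappa|\le3$, then $\sin^2(\kappa\cdot h/2)\le1/4$. The right side is therefore at most $v(h)+16\mathcal T$. Thus $\omega(1/3)\le16\mathcal T$, and $\mathcal S\le3\,\omega(1/3)\le48\mathcal T$.

**Step 2: the Dirichlet case.** Let $H=-\Delta-1$ on $\mathbb R^d$. Let $\Pi$ be the projection onto the Dirichlet eigenfunctions with eigenvalue below 1, extended by zero. Then $\chi-\Pi$ is also a projection, and

$$R^D_1=\|H_-^{1/2}\Pi\|_2^2-\|H_+^{1/2}\Pi\|_2^2,\qquad W_1=\|H_-^{1/2}\chi\|_2^2 .$$

Let $F_0$ and $F_1$ be the Fourier projections onto $|\xi|<1/2$ and $|\xi|>2$. Since $H_-\ge\frac34F_0$ and $H_+\ge3F_1$,

$$W_1-R_1^D=\|H_-^{1/2}(\chi-\Pi)\|_2^2+\|H_+^{1/2}\Pi\|_2^2\ge\tfrac34\|(\chi-\Pi)F_0\|_2^2+3\|F_1\Pi\|_2^2 .$$

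On the other hand,

$$\|F_1\chi F_0\|_2\le\|(\chi-\Pi)F_0\|_2+\|F_1\Pi\|_2 .$$

Hence

$$W_1-R^D_1\ge c\,\|F_1\chi F_0\|_2^2=\frac c{(2\pi)^d}\int_{|\xi|<1/2}\int_{|\eta|>2}|\hat\chi(\eta-\xi)|^2\,d\eta\,d\xi\ge c'\,\mathcal T .$$

**Step 3: the Neumann case.** Now let $H=-\Delta^N-1$ on $L^2(\Omega)$. We may assume that $R_1^N=\operatorname{tr}H_-$ is finite. Let $e_\xi\in H^1(\Omega)$ be the plane wave $e^{i\xi\cdot x}$, $x\in\Omega$. Then

$$R_1^N=(2\pi)^{-d}\int\|H_-^{1/2}e_\xi\|^2d\xi,\qquad\|H_-^{1/2}e_\xi\|^2-\|H_+^{1/2}e_\xi\|^2=(1-|\xi|^2)|\Omega| .$$

Consequently

$$(2\pi)^d(R_1^N-W_1)=\int_{|\xi|<1}\|H_+^{1/2}e_\xi\|^2d\xi+\int_{|\eta|>1}\|H_-^{1/2}e_\eta\|^2d\eta.\tag{20}$$

For $f\in L^2(\Omega)$ we have the two bounds

$$\int|\langle H_-^{1/2}e_\xi,f\rangle|^2d\xi\le(2\pi)^d\|f\|^2,\qquad\int_{|\eta|>1}\frac{|\langle f,H_+^{1/2}e_\eta\rangle|^2}{|\eta|^2}\,d\eta\le(2\pi)^d\|f\|^2.\tag{21}$$

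The first follows from Plancherel's theorem and $H_-\le1$. For the second, take $g\in C_c(\{|\eta|>1\})$ and $u=\int g(\eta)|\eta|^{-1}e_\eta\,d\eta$. Then

$$\|H_+^{1/2}u\|^2\le\|\nabla u\|_{L^2(\Omega)}^2\le(2\pi)^d\|g\|_{L^2}^2,$$

and the bound follows by duality.

Evaluating the sesquilinear form of $H$ on two plane waves gives

$$(\xi\cdot\eta-1)(2\pi)^{d/2}\hat\chi(\eta-\xi)=\langle H_+^{1/2}e_\xi,H_+^{1/2}e_\eta\rangle-\langle H_-^{1/2}e_\xi,H_-^{1/2}e_\eta\rangle .$$

Divide by $|\eta|$, take squared moduli, and integrate over $|\xi|<1<|\eta|$. Apply (21) in $\eta$ to the first term on the right, and in $\xi$ to the second. With (20) this yields

$$\int_{|\xi|<1}\int_{|\eta|>1}\frac{(1-\xi\cdot\eta)^2}{|\eta|^2}\,|\hat\chi(\eta-\xi)|^2\,d\eta\,d\xi\le C\,(R_1^N-W_1).$$

Write $\eta=\xi+\kappa$ with $|\kappa|>3$. Keep only those $\xi$ in the unit ball with $\xi\cdot\kappa\le-|\kappa|/2$; they form a cap of fixed positive volume. On this cap, $1-\xi\cdot\eta\ge|\kappa|/2$ and $1<|\eta|\le2|\kappa|$. The left side is therefore at least $c\,\mathcal T$.

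Step 1 completes the proof in both cases. ∎

## 6. Proof of Theorem 1

For $\gamma\ge1$ the result is classical, so let $0<\gamma<1$ and $\lambda=1$. Let $D(\mu)$ denote either $W_0(\mu)-N^D(\mu)$ or $N^N(\mu)-W_0(\mu)$.

By (2), $\mathcal S(\mu)\le2\mu^{(d-1)/2}\mathcal S\le2\mathcal S$ for $0<\mu\le1$. Theorem 3 and Proposition 5 therefore give

$$D(\mu)\ge-2C_d\,\mathcal S\quad(0<\mu\le1),\qquad\int_0^1D(\mu)\,d\mu\ge c_d\,\mathcal S .$$

The function $(1-\mu)^{\gamma-1}-1$ is nonnegative on $(0,1)$ and has integral $1/\gamma-1$. Hence

$$\int_0^1(1-\mu)^{\gamma-1}D(\mu)\,d\mu\ge\Big(c_d-2C_d\big(\tfrac1\gamma-1\big)\Big)\mathcal S .$$

The left side equals $(W_\gamma-R_\gamma^D)/\gamma$ in the Dirichlet case and $(R^N_\gamma-W_\gamma)/\gamma$ in the Neumann case. The right side is nonnegative whenever

$$\gamma\ge\gamma_d:=\frac{2C_d}{2C_d+c_d}.$$

This number is less than 1 and depends only on $d$. ∎

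## References

1. F. V. Atkinson, *Discrete and Continuous Boundary Problems*, Academic Press, 1964.
2. F. A. Berezin, Covariant and contravariant symbols of operators, *Math. USSR-Izv.* 6 (1972).
3. N. Filonov, On the Pólya conjecture for the Neumann problem in planar convex domains, *Comm. Pure Appl. Math.* 78 (2025).
4. N. Filonov, M. Levitin, I. Polterovich, D. A. Sher, Pólya's conjecture for Euclidean balls, *Invent. Math.* 234 (2023).
5. R. L. Frank, S. Larson, Semiclassical inequalities for Dirichlet and Neumann Laplacians on convex domains, *Comm. Pure Appl. Math.* 79 (2026), 762–822.
6. R. L. Frank, S. Larson, P. Pfeiffer, *Improved semiclassical eigenvalue estimates for the Laplacian and the Landau Hamiltonian*.
7. P. Kröger, Upper bounds for the Neumann eigenvalues on a bounded domain in Euclidean space, *J. Funct. Anal.* 106 (1992).
8. A. Laptev, Dirichlet and Neumann eigenvalue problems on domains in Euclidean spaces, *J. Funct. Anal.* 151 (1997).
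9. A. Laptev, T. Weidl, Sharp Lieb–Thirring inequalities in high dimensions, *Acta Math.* 184 (2000).
10. P. Li, S.-T. Yau, On the Schrödinger equation and the eigenvalue problem, *Comm. Math. Phys.* 88 (1983).
11. Yu. Netrusov, Yu. Safarov, Weyl asymptotic formula for the Laplacian on domains with rough boundaries, *Comm. Math. Phys.* 253 (2005).
12. V. Ryzhov, *Linear operators and operator functions associated with spectral boundary value problems*, arXiv, April 2009.
13. R. Seeley, An estimate near the boundary for the spectral function of the Laplace operator, *Amer. J. Math.* 102 (1980).
14. R. Speciel, *Planar Dirichlet eigenvalue bounds from a trace identity*, arXiv:2610.05636.
15. Q. Tang, Z. Wang, *Strict Dirichlet Pólya inequality for simply connected planar domains*, arXiv:2610.13139.
16. Q. Tang, Z. Wang, *Strict Neumann Pólya inequality for simply connected planar Lipschitz domains*, arXiv:2612.14211.
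17. *Improved leading coefficient in the individual Berezin–Li–Yau bound via energy orthogonality*, arXiv:2609.23923.
18. *Improved Berezin–Li–Yau bounds for Dirichlet eigenvalues via Fourier coupling and frequency concentration*, arXiv:2611.01741.
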